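\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\BB{{\mathcal B}}
\def\DD{{\mathcal D}}
\def\FF{{\mathcal F}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{A problem on multipliers of exponential type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W\geqslant 1$ be a function on the real line. A multiplier for $W$ is a non-zero entire function $f$ of exponential type such that $fW$ is bounded. The multiplier problem asks which $W$ have multipliers, and how small their type can be. The two theorems of Beurling and Malliavin answer it when $\log W$ is Lipschitz and when $W$ takes only the values $1$ and $\infty$.

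We give a formula for the infimum of the types that holds for every $W$, and a similar formula for $L^p$-norms with respect to an arbitrary measure. As an application we find the critical length of the gap in the interpolation problem for stationary processes.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{Multipliers}
Denote by $\BB$ the set of entire functions $f\not\equiv0$ of exponential type that are bounded on $\R$, and by $\tau(f)$ the type of $f$. These functions are Fourier transforms of compactly supported distributions, and $\tau(f)$ measures the size of the support. A basic question of Fourier analysis is how small such a function can be on the line.

Let $d\Pi=dx/(1+x^2)$. Every $f\in\BB$ satisfies $\log|f|\in L^1(\Pi)$. Beurling and Malliavin \cite{BM1} showed that for regular majorants there is no other restriction. Their theorem has found many uses, from completeness of exponentials \cite{BM2} to the fractal uncertainty principle \cite{BD}. For irregular majorants there are further restrictions, and our purpose is to find all of them.

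\subsection{The multiplier problem}
By a \emph{weight} we mean any function $W:\R\to[1,\infty]$. Put
\begin{equation}\label{sigma}
\sigma(W)=\inf\{\ \tau(f)\ |\ f\in\BB,\ \ \sup_\R|f|W<\infty\ \}.
\end{equation}
Throughout, $0\cdot\infty=0$ and $\inf\emptyset=\infty$. One says that $W$ \emph{admits multipliers} if $\sigma(W)=0$. The problem is to describe such weights and, more generally, to compute $\sigma(W)$ from $W$.

This includes the problem on the radius of completeness. Indeed, if $W=\infty$ on a sequence $\Lambda$ and $W=1$ elsewhere, then the condition in \eqref{sigma} says that $f$ vanishes on $\Lambda$.

\subsection{General case $p<\infty$}
For a positive Borel measure $\mu$ on $\R$, not necessarily locally finite, and $0<p<\infty$ put
$$\sigma_p(\mu)=\inf\{\ \tau(f)\ |\ f\in\BB,\ \ \textstyle\int|f|^pd\mu<\infty\ \}.$$
This quantity is the counterpart of the exponential type of a measure studied in \cite{Type}. The type tells us when band-limited functions become dense in $L^p(\mu)$. The number $\sigma_p(\mu)$ tells us when the first of them appears there.

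\subsection{The interpolation problem}
Suppose that a stationary process is observed at all times outside $(-a,a)$. For which $a$ can the missing part be recovered without error? This question goes back to Kolmogorov and Krein; see \cite{DM}. It is classical that it reduces to the existence of entire functions of type at most $a$ in $L^2(dx/w)$, where $w$ is the spectral density. Thus the critical value of $a$ is $\sigma_2(dx/w)$.

\subsection{Known results}
For measurable $W$ the condition $\log W\in L^1(\Pi)$ is necessary for $\sigma(W)<\infty$. If $W$ is even and increases on $\R_+$, it implies $\sigma(W)=0$ by the classical results of Paley--Wiener, Ingham and Levinson. Beurling and Malliavin replaced monotonicity with the Lipschitz condition on $\log W$, or with a finite energy condition. Without some regularity the implication is false. Proofs, examples and further sufficient conditions can be found in \cite{Koosis, MNH, BH}, and extensions to Toeplitz kernels in \cite{MP}.

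The closest earlier results are two criteria. Koosis \cite[Chapter XI]{Koosis} considered weights with a mild local regularity. He proved that they admit multipliers if and only if, for every $a>0$, the Poisson integral of $\log W$ minus $a|\Im z|$ has a finite superharmonic majorant in the plane. Havin and Mashreghi \cite{HM} described admissible majorants by an equation involving the Hilbert transform of $\log W$ and two unknown functions. In both cases the question is traded for another global existence problem. To our knowledge, no criterion in terms of the local behavior of a general weight has been available.

\subsection{Approach and goals of the paper}
Our criterion is stated in terms of logarithmic energy, following Poltoratski's solution of the gap and type problems \cite{Gap, Type}; see also the lectures \cite{Lect}. The key idea there, which develops a lemma of de Branges \cite{dBr}, is that the obstruction is carried by an extremal annihilating measure. Such a measure is discrete and its Cauchy transform has no zeros. Hence its masses are determined by its support, and one can compare them with the weight through the logarithmic energy of the support, interval by interval.

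One step of our argument resembles this. On each interval $I$ we choose a finite set $X$ that is extremal for the weighted energy. If $Q$ is the monic polynomial vanishing on $X$, the measure $\sum_{x\in X}\delta_x/Q'(x)$ annihilates polynomials of low degree and has a zero-free Cauchy transform. Measures of this kind show how many zeros a multiplier must spend on $I$. The result is an integer $N_W(I)$, defined by explicit inequalities for $W$ on $I$. Theorem \ref{main} says that $\sigma(W)/\pi$ is the Beurling--Malliavin density of $N_W$.

Both Beurling--Malliavin theorems are used in the proof, so we do not obtain new proofs of them. We also do not discuss whether the infimum in \eqref{sigma} is attained.

\subsection{Contents}
\begin{itemize}
\item Section \ref{prelim} fixes the notation, recalls the Beurling--Malliavin theorems and defines $N_W$.
\item Section \ref{results} contains the main results.
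\item Section \ref{cor} relates them to the classical theorems and gives applications.
\item Section \ref{lemmas} is devoted to auxiliary statements.
\item Section \ref{proofs} completes the proofs.
\end{itemize}

\section{\bf Preliminaries}\label{prelim}

\subsection{Functions of exponential type}
We use the following standard facts \cite[Lectures 6, 16, 17]{Levin}. If $f\in\BB$ and $|f|\leqslant1$ on $\R$, then
\begin{equation}\label{PL}
|f(z)|\leqslant e^{\tau(f)|\Im z|}.
\end{equation}
The type of $f\in\BB$ is determined by its growth on the imaginary axis. The number of its zeros in $|z|<r$ is at most $(2\tau(f)/\pi+o(1))r$. The sums $\sum_{|\l|<R}1/\l$ over the zeros $\l\neq0$ have a limit as $R\to\infty$, and
\begin{equation}\label{Had}
f(z)=cz^me^{i\beta z}\lim_{R\to\infty}\prod_{0<|\l|<R}\Big(1-\frac z\l\Big),\qquad\beta\in\R.
\end{equation}

\subsection{Short families}
For a bounded interval $I$ we denote by $|I|$ its length, by $c_I$ its center and by $tI$ the concentric interval of length $t|I|$. Put
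$$s(I)=\frac{|I|^2}{1+c_I^2}.$$
A family of intervals, disjoint or not, is \emph{short} if $\sum s(I)<\infty$, and \emph{long} otherwise. A \emph{short partition} is a partition of $\R$ into a short family of intervals $[a,b)$ whose lengths are bounded away from zero. In a short partition $|I|=o(|c_I|)$ as $|c_I|\to\infty$.

Let $\DD$ be the family of dyadic intervals $[k2^j,(k+1)2^j)$ with $k\in\Z$ and $j\geqslant0$. We call $[0,2^j)$ and $[-2^j,0)$ \emph{central}, and we call $[2^j,2^{j+1})$ and $[-2^{j+1},-2^j)$ \emph{blocks}. Every non-central dyadic interval lies in a block. The following properties are immediate.
\begin{itemize}
\item[(S1)] The sum of $s(I)$ over all $I\in\DD$ of a given length is at most $\pi^2$. In particular, dyadic intervals of bounded length form a short family.
\item[(S2)] Central intervals and blocks have $s(I)\geqslant1/4$, so a short family contains only finitely many of them.
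\item[(S3)] If $J\subset I$ are dyadic and $|I|=M|J|$, then $s(I)\leqslant4M^2s(J)$.
\end{itemize}

\subsection{The Beurling--Malliavin theorems}
Real sequences in this paper have no finite accumulation points and may have multiple points. For such a sequence $Z$ let $n_Z$ be its counting function: the non-decreasing step function with $n_Z(0)=0$ whose jump at each point equals its multiplicity. The exterior density of $Z$ is
$$D^*(Z)=\inf\{\ a>0\ |\ n_{Z'}(x)-ax\in L^1(\Pi)\textrm{ for some }Z'\supset Z\ \}.$$

\begin{thmA}[\cite{BM1}; see \cite{Koosis, MNH}]
Let $\Omega\geqslant0$ be a Lipschitz function in $L^1(\Pi)$. For every $\e>0$ there is $f\in\BB$ with $\tau(f)\leqslant\e$ and $|f|\leqslant e^{-\Omega}$ on $\R$.
\end{thmA}

\begin{thmB}[\cite{BM2}; see {\cite[Chapters IX, X]{Koosis}}]
The infimum of $\tau(f)$ over all $f\in\BB$ vanishing on $Z$, with multiplicities, equals $\pi D^*(Z)$.
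\end{thmB}

\subsection{Stable sets}\label{stable}
Think of a finite set in an interval as a system of unit charges repelling each other by the logarithmic law. We ask that the weight at each charge outweigh the potential of the others.

\medskip\noindent\textbf{Main Definition.}
A finite set $X\subset I$ is \emph{$W$-stable in $I$} if
\begin{equation}\label{st}
\log W(x)\geqslant\sum_{y\in X,\ y\neq x}\log\frac{|I|}{|x-y|}\qquad\textrm{for every }x\in X.
\end{equation}
We denote by $N_W(I)$ the supremum of the cardinalities of such sets.

\medskip
All terms in \eqref{st} are non-negative, so a subset of a stable set is stable.

\begin{rem}
If $X$ is stable and has $m$ points, summation of \eqref{st} gives
$$\sum_{x\in X}\log W(x)\geqslant m(m-1)\log|I|-\sum_{x\neq y}\log|x-y|.$$
Up to the term $m\log|I|$, the right side is the energy deficit used in \cite{Gap, Type} to define $d$-uniform sequences. Here we need the inequality at each point separately. Otherwise one huge value of $W$, which a single zero removes, would pay for the whole set.
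\end{rem}

\noindent\textbf{Key example.}
Let $n\in I\cap\Z$, $I\in\DD$, and suppose that $W=e^h$ on $[n,n+1)$. The $m$ points $n+k/m$, $0\leqslant k<m$, form a stable set if $(m-1)\log(m|I|)\leqslant h$. Take $m=\lfloor d|I|\rfloor+1$, where $d>0$. We find that
\begin{equation}\label{key}
|I|\leqslant\frac1{2d+2}\cdot\frac h{\log(e+h)}\quad\Longrightarrow\quad N_W(I)>d|I|.
\end{equation}
Indeed, in this case $m|I|\leqslant(d+1)|I|^2\leqslant h^2$, and so $(m-1)\log(m|I|)\leqslant2d|I|\log(e+h)\leqslant h$.

\section{\bf Main Results}\label{results}

\subsection{Main Theorem}

\begin{thm}\label{main}
For every function $W:\R\to[1,\infty]$,
$$\sigma(W)=\pi\inf\Big\{\ d>0\ \Big|\ \sum_{I\in\DD,\ N_W(I)>d|I|}\frac{|I|^2}{1+c_I^2}<\infty\ \Big\}.$$
In particular, $W$ admits multipliers if and only if this series converges for every $d>0$.
\end{thm}

The proof is given in section \ref{proofs}. No regularity of $W$ is assumed, not even measurability or local boundedness.

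\subsection{Measures}
For a positive Borel measure $\mu$ let $N_{\mu,p}(I)$ be the least $n\geqslant0$ for which some monic polynomial $P$ of degree $n$ satisfies
\begin{equation}\label{mup}
\int_I|P|^pd\mu\leqslant|I|^{pn}.
\end{equation}
If there is no such $n$, put $N_{\mu,p}(I)=\infty$.

\begin{thm}\label{meas}
For every positive Borel measure $\mu$ on $\R$ and $0<p<\infty$,
$$\sigma_p(\mu)=\pi\inf\Big\{\ d>0\ \Big|\ \sum_{I\in\DD,\ N_{\mu,p}(I)>d|I|}\frac{|I|^2}{1+c_I^2}<\infty\ \Big\}.$$
\end{thm}

Suppose that $p=2$ and that $\mu|_I$ is finite and has infinite support. Then the least value of the integral in \eqref{mup} is $H_{n+1}/H_n$, where
$$H_n=\det\Big(\int_Ix^{j+k}d\mu\Big)_{0\leqslant j,k<n},\qquad H_0=1.$$
So in this case $N_{\mu,2}(I)$ is computed from finitely many moments of $\mu|_I$.

\subsection{A general sufficient condition}
The next condition involves only the suprema of $W$ over unit intervals. We will see in section \ref{sparse} that it is sharp.

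\begin{thm}\label{suff}
Let $W$ be a locally bounded weight. For $n\in\Z$ put
$$h_n=\sup_{[n,n+1)}\log W,\qquad g_n=\frac{h_n}{\log(e+h_n)}.$$
Suppose that for every $\e>0$ the intervals $I\in\DD$ satisfying
\begin{equation}\label{sc}
\sum_{n\in I,\ h_n\geqslant\e|I|}g_n\geqslant\e|I|
\end{equation}
form a short family. Then $W$ admits multipliers.
\end{thm}

\begin{proof}
Fix $0<d<1$. By theorem \ref{main} and (S1), it is enough to show that $N_W(I)>d\ell$ implies \eqref{sc} with $\e=d/12$, provided that $\ell=|I|$ is large.

One of the halves of $I$ contains a set $X$, stable in $I$, with more than $d\ell/2$ points. By \eqref{st}, $\log W\geqslant(\#X-1)\log2\geqslant d\ell/4$ on $X$. Suppose that $[n,n+1)$ contains $m_n\geqslant1$ points of $X$. Then $h_n\geqslant d\ell/4\geqslant\log\ell$, and \eqref{st} also gives $h_n\geqslant(m_n-1)\log\ell$. Hence $m_n\leqslant2h_n/\log\ell$.

If all these $h_n$ are at most $\ell^2$, then $m_n\leqslant6g_n$, and summation gives \eqref{sc}. If one of them exceeds $\ell^2$, then the corresponding $g_n$ alone exceeds $\ell$.
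\end{proof}

\section{\bf Classical results and further corollaries}\label{cor}

\subsection{The two Beurling--Malliavin theorems}
Let $W=\infty$ on a sequence $\Lambda$ of distinct points and $W=1$ elsewhere. A set with at least two points is stable exactly when it lies in $\Lambda$. Hence $N_W(I)=\max(1,\#(\Lambda\cap I))$, and theorem \ref{main} turns into a dyadic form of the formula for the radius of completeness.

Now let $\log W$ be Lipschitz and belong to $L^1(\Pi)$. If $h_n\geqslant\e|I|$ for some $n\in I$, then $\int_{3I}\log W\geqslant\eta|I|^2$, where $\eta>0$ depends only on $\e$ and the Lipschitz constant. Such intervals form a short family by lemma \ref{phi} below. So theorem \ref{suff} contains Theorem A.

\subsection{Changes of variable}
A non-linear change of variable destroys analyticity and does not respect the Hilbert transform. Nevertheless, it cannot destroy multipliers.

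\begin{thm}\label{change}
Let $\varphi:\R\to\R$ satisfy $(x-y)/K\leqslant\varphi(x)-\varphi(y)\leqslant L(x-y)$ for all $x>y$, where $K,L>0$. Then for every weight $W$
$$\sigma(W\circ\varphi)\leqslant L\,\sigma(W).$$
In particular, the class of weights admitting multipliers is invariant under bi-Lipschitz changes of variable.
\end{thm}

Equality holds for linear $\varphi$ with slope $L$.

\begin{proof}
Let $\pi d>\sigma(W)$. By theorem \ref{main} and lemmas \ref{stop} and \ref{dual}, there are a short partition $\{I_k\}$ and monic polynomials $P_k$, with zeros in $\bar I_k$ and of degrees $n_k\leqslant d|I_k|$, such that $W|P_k|\leqslant4|I_k|^{n_k}$ on $I_k$.

The intervals $J_k=\varphi^{-1}(I_k)$ also form a short partition, and $n_k\leqslant dL|J_k|$. Let $Q_k$ be the monic polynomial whose zeros are the preimages of the zeros of $P_k$. For $x\in J_k$,
$$W(\varphi(x))\frac{|Q_k(x)|}{|J_k|^{n_k}}\leqslant(KL)^{n_k}\,W(\varphi(x))\frac{|P_k(\varphi(x))|}{|I_k|^{n_k}}\leqslant4e^{A|J_k|},$$
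where $A=1+dL\log(KL)$. Lemma \ref{glue} now gives multipliers for $W\circ\varphi$ of type at most $\pi dL+\e$, for every $\e>0$.
\end{proof}

\subsection{Sparse and random weights}\label{sparse}
In this subsection $W=e^{h_n}$ on $[n,n+1)$, where $0\leqslant h_n<\infty$, and $g_n=h_n/\log(e+h_n)$.

\begin{thm}\label{lac}
I) Suppose that $h_n=0$ outside a sequence of positive integers $n_k$ with $n_{k+1}\geqslant2n_k$. Then $\sigma(W)=0$ if $\sum g_{n_k}^2/n_k^2<\infty$, and $\sigma(W)=\infty$ otherwise.

II) Suppose that the $h_n$ are independent and identically distributed. Then almost surely $\sigma(W)=0$ if $\mathbb E\,g_0<\infty$, and $\sigma(W)=\infty$ otherwise.
\end{thm}

For comparison, in case II the logarithmic integral converges almost surely as soon as $\mathbb E\sqrt{h_0}<\infty$.

\begin{proof}
I) Each block contains at most one $n_k$. Let the series converge. A non-central interval satisfying \eqref{sc} contains some $n_k$ and has length at most $g_{n_k}/\e$. For a given $k$ such intervals contribute $O(g_{n_k}^2/n_k^2)$ to $\sum s(I)$. Since $\sum_{n_k<R}g_{n_k}=o(R)$, only finitely many central intervals satisfy \eqref{sc}. Theorem \ref{suff} applies.

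Let the series diverge, and fix $d>0$. We may ignore those $k$ for which $g_{n_k}<2d+2$. For the others let $I_k$ be the largest non-central dyadic interval that contains $n_k$ and has length at most $g_{n_k}/(2d+2)$. These intervals are distinct, and $s(I_k)\geqslant c\min(1,g_{n_k}^2/n_k^2)$ with $c=c(d)>0$. So they form a long family. By \eqref{key}, $N_W(I_k)>d|I_k|$.

II) Let $\mathbb E\,g_0<\infty$ and fix $\e>0$. Choose $K$ so that the variables $Y_n=g_n\mathbf 1_{\{h_n\geqslant K\}}$ have mean less than $\e/2$, and put $S_m=Y_1+\dots+Y_m$. By Spitzer's theorem \cite{Spitzer},
$$\sum_m\frac1m\,\mathbb P(S_m\geqslant\e m/2)<\infty.$$
An interval of length $\ell\geqslant K/\e$ satisfies \eqref{sc} with probability at most $p_\ell=\mathbb P(S_\ell\geqslant\e\ell)$. Since $p_\ell\leqslant\mathbb P(S_m\geqslant\e m/2)$ for $\ell\leqslant m<2\ell$, we get $\sum_jp_{2^j}<\infty$. By (S1), the sum of $s(I)$ over the intervals satisfying \eqref{sc} has finite expectation. Taking $\e=1,1/2,\dots$ we see that theorem \ref{suff} applies almost surely.

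Let $\mathbb E\,g_0=\infty$. By the Borel--Cantelli lemma, almost surely for every $d$ there are infinitely many $n>0$ with $g_n\geqslant(4d+4)n$. Each of them lies in a central interval of length at most $2n$. By \eqref{key} this interval has $N_W(I)>d|I|$. By (S2) such intervals form a long family.
\end{proof}

\subsection{Dependence on $p$}
The exponential type of a measure is the same for all $p>1$ \cite{Type}. For $\sigma_p$ the situation is different. The next example also shows that it matters that zeros come in whole numbers.

\begin{thm}
Let $\beta>0$, and let $\mu$ spread the mass $e^{\beta n}$ uniformly over $[n,n+e^{-n}]$ for each $n=1,2,\dots$ Then $\sigma_p(\mu)=\pi\lceil\beta/p\rceil$.
\end{thm}

\begin{proof}
Put $m=\lceil\beta/p\rceil$. The function $(\sin\pi z)^m(z^{-1}\sin\e z)^k$ lies in $L^p(\mu)$ if $pk\geqslant2$. Hence $\sigma_p(\mu)\leqslant\pi m$.

Let $d<m$, let $I\subset[1,\infty)$ be dyadic of length $\ell\geqslant2$, and let $P$ be monic of degree at most $d\ell$. For some integer $n\in I$, at most $m-1$ zeros of $P$ have real parts in $(n-\frac14,n+\frac34]$. At least half of $[n,n+e^{-n}]$ lies at distance at least $e^{-n}/(4m)$ from these zeros. The other zeros are at distance at least $1/4$. Therefore
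$$\int_I|P|^pd\mu\geqslant\tfrac12\,e^{(\beta-p(m-1))n}(4m)^{-p(m-1)}4^{-pd\ell}.$$
Since $\beta>p(m-1)$, this exceeds $\ell^{pd\ell}$ if $I$ lies to the right of $C\ell\log\ell$, with $C$ large. Thus $N_{\mu,p}(I)>d\ell$ for all such $I$. Their contribution to $\sum s(I)$ is at least $c/\log\ell$, and the sum of these numbers over $\ell=2^j$ diverges. By theorem \ref{meas}, $\sigma_p(\mu)\geqslant\pi d$.
\end{proof}

\subsection{Interpolation of stationary processes}
Let $\Delta$ be a finite positive measure on $\R^k$, the spectral measure of a stationary process $\{X_t\}_{t\in\R^k}$. Let $w$ be the density of its absolutely continuous part. We say that the ball of radius $a$ \emph{can be interpolated} if the variables $X_t$ with $|t|\geqslant a$ span the same closed subspace as all the $X_t$. Equivalently, the exponentials $e^{it\cdot\xi}$ with $|t|\geqslant a$ are complete in $L^2(\Delta)$.

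For $k=1$ put $d\mu=dx/w(x)$. For $k\geqslant2$ assume that $w(\xi)=w_0(|\xi|)$ and put $d\mu=dx/w_0(|x|)$ on $\R$.

\begin{thm}\label{interp}
Let $d_*$ be the infimum of all $d>0$ for which the intervals $I\in\DD$ with $N_{\mu,2}(I)>d|I|$ form a short family. The ball of radius $a$ can be interpolated if $a<\pi d_*$, and cannot be interpolated if $a>\pi d_*$.
\end{thm}

\begin{proof}
By theorem \ref{meas}, $\pi d_*=\sigma_2(\mu)$. We recall the classical reduction. If $g\in L^2(\Delta)$ is orthogonal to the exponentials, then the Fourier transform of $g\Delta$ vanishes for $|t|\geqslant a$. Hence $g\Delta=F\,d\xi$, where $F$ is entire and
\begin{equation}\label{F}
|F(\zeta)|\leqslant Ce^{a|\Im\zeta|},\qquad\int_{\R^k}\frac{|F|^2}w\,d\xi<\infty.
\end{equation}
Conversely, an entire $F$ satisfying \eqref{F} is integrable by the Cauchy--Schwarz inequality. By the Paley--Wiener theorem it gives such a $g$, equal to $F/w$ off a Lebesgue null set carrying the singular part of $\Delta$, and to zero on that set. So interpolation fails exactly when there is $F\not\equiv0$ satisfying \eqref{F}. This settles the case $k=1$.

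Let $k\geqslant2$. Given such an $F$, for almost every unit vector $\theta$ the function $(\sin\e x)^kF(x\theta)$ belongs to $\BB\cap L^2(\mu)$. Its type is at most $a+k\e$. Hence $\sigma_2(\mu)\leqslant a$.

Conversely, let $f\in\BB\cap L^2(\mu)$ and $\tau(f)<a$. Multiplying by $(x^{-1}\sin\e x)^k$, we may assume that $\int|f|^2|x|^{k-1}d\mu<\infty$. We may also assume that $f$ is even: take its even part or, if $f$ is odd, multiply by $\sin\e x$. For small $\e$ the type remains less than $a$. Then $F(\zeta)=f(\sqrt{\zeta\cdot\zeta})$ is entire, and it satisfies \eqref{F} because $|\Im\sqrt{\zeta\cdot\zeta}|\leqslant|\Im\zeta|$.
\end{proof}

\section{\bf Proofs: Auxiliary Statements}\label{lemmas}

We will repeatedly use the following observation. If each zero of a monic polynomial $P$ is replaced by the nearest point of $\bar I$, then $|P|$ does not increase on $I$.

\subsection{Two lemmas on short families}
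Dyadic stopping arguments of this kind are familiar in the subject; compare \cite{MNH}.

\begin{lem}\label{phi}
Let $0\leqslant\Phi\in L^1(\Pi)$ and $\eta>0$. The intervals $I\in\DD$ with $\int_{3I}\Phi\,dx\geqslant\eta|I|^2$ form a short family.
\end{lem}

\begin{proof}
The interval $3I$ consists of three dyadic intervals $I'$ of length $|I|$, and $s(I)\leqslant9s(I')$ for each of them. So it is enough to consider the family $\FF$ of those $I$ for which $\int_I\Phi\,dx\geqslant\eta|I|^2/3$.

Since $\int_{-R}^R\Phi\,dx=o(R^2)$, only finitely many members of $\FF$ are central. Discard them. Each remaining member lies in a maximal one, and the maximal ones are disjoint. For a maximal $I$ we have $s(I)\leqslant12\eta^{-1}\int_I\Phi\,d\Pi$. Also, the sum of $s(J)$ over all dyadic $J\subset I$ is at most $4s(I)\sum_{m\geqslant0}2^{-m}=8s(I)$.
\end{proof}

\begin{lem}\label{stop}
If $\FF\subset\DD$ is short, then there is a short partition of $\R$ into dyadic intervals that do not belong to $\FF$.
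\end{lem}

\begin{proof}
By (S2), for some $j$ no central interval or block of length at least $2^j$ belongs to $\FF$. Keep the two central intervals of length $2^j$ and split the rest of the line into blocks. Bisect each block, and then its parts, as long as the current interval is longer than $1$ and neither of its halves belongs to $\FF$. Every resulting interval lies outside $\FF$, and it either has length $1$ or has a half in $\FF$. The partition is short by (S1) and (S3).
\end{proof}

\subsection{Extremal discrete measures on an interval}
The next lemma resembles the extremal measure argument of \cite{dBr, Type}. The sets chosen in part II are almost extremal weighted Fekete sets \cite{ST}, with the number of points left free.

\begin{lem}\label{dual}
Let $W$ be a weight and $I$ a bounded interval.

I) If a monic polynomial $P$ of degree $n$ satisfies $\sup_IW|P|<|I|^n/(n+1)$, then $N_W(I)\leqslant n$.

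II) If $N_W(I)<\infty$, then there is a monic polynomial $P$ of degree $n\leqslant N_W(I)$, with zeros in $\bar I$, such that $W|P|\leqslant4|I|^n$ on $I$.
\end{lem}

\begin{proof}
I) Otherwise there is a stable set $X$ with exactly $n+1$ points. Put
$$Q(z)=\prod_{x\in X}(z-x),\qquad\nu=\sum_{x\in X}\frac{\delta_x}{Q'(x)}.$$
By the Lagrange interpolation formula, $\int P\,d\nu=1$. Condition \eqref{st} says that $1/|Q'(x)|\leqslant W(x)/|I|^n$ on $X$. Hence $1\leqslant(n+1)|I|^{-n}\sup_IW|P|$, a contradiction.

II) For $M\geqslant1$ let $W_M=\min(W,M)$. For a finite set $X\subset I$ put
$$G(X)=\prod_{x\in X}\frac{W_M(x)}2\prod_{x,y\in X,\ x<y}\frac{y-x}{|I|},\qquad G(\emptyset)=1.$$
If $X$ has $m$ points, at least $m/2$ of them lie in the same half of $I$. Hence $G(X)\leqslant M^m2^{-m(m-2)/8}$, and $G$ is bounded. Choose $X$ with $G(X)>\frac12\sup G$.

For $x\in X$ we have
$$\frac12<\frac{G(X)}{G(X\setminus\{x\})}=\frac{W_M(x)}2\prod_{y\in X,\ y\neq x}\frac{|x-y|}{|I|}.$$
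So $X$ is $W$-stable, and $n=\#X\leqslant N_W(I)$. Let $P_M$ be the monic polynomial of degree $n$ vanishing on $X$. For $x\in I\setminus X$ we have
$$2>\frac{G(X\cup\{x\})}{G(X)}=\frac{W_M(x)|P_M(x)|}{2|I|^n}.$$
Thus $W_M|P_M|\leqslant4|I|^n$ on $I$.

Along some sequence $M\to\infty$ the degree $n$ is constant and the zeros of $P_M$ converge. The limit polynomial $P$ satisfies $W_{M'}|P|\leqslant4|I|^n$ for every fixed $M'$. It remains to let $M'\to\infty$.
\end{proof}

\subsection{Real zeros}
The following reduction is classical; see \cite[Chapter IX]{Koosis}.

\begin{lem}\label{real}
For every $f\in\BB$ there is $g\in\BB$, with only real zeros, such that $\tau(g)\leqslant\tau(f)$ and $|g|\leqslant|f|$ on $\R$.
\end{lem}

\begin{proof}
In \eqref{Had} drop the factor $e^{i\beta z}$ and replace each $1/\l$ with $\Re(1/\l)$. The new product $g$ converges locally uniformly. Its zeros are real, and $|g|\leqslant|f|$ on $\R$ factor by factor.

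The new zeros $\l'$ satisfy $|\l'|\geqslant|\l|$. So there are $O(r)$ of them in $|z|<r$, and $\sum_{|\l'|<r}1/\l'$ differs from $\Re\sum_{|\l|<r}1/\l$ by $O(1)$. By Lindel\"of's theorem $g$ has exponential type. Finally, as $|y|\to\infty$,
$$\log|g(iy)|\leqslant\frac12\sum_{\l\neq0}\log\Big(1+\frac{y^2}{|\l|^2}\Big)+O(\log|y|)\leqslant(\tau(f)+o(1))|y|.\qedhere$$
\end{proof}

\subsection{From an entire function to polynomials}
The last two lemmas compare functions of type $\pi d$ with polynomials of degree $d|I|$. Both comparisons are pointwise, which is why they apply to every weight and every measure.

\begin{lem}\label{local}
Let $f\in\BB$, $|f|\leqslant1$ on $\R$, and $\pi d>\tau(f)$. Then there are $\kappa>0$ and a short family $\FF\subset\DD$ with the following property. For every $I\in\DD\setminus\FF$ there is a monic polynomial $P$ of degree $n\leqslant d|I|$ such that
$$|P(x)|\leqslant e^{-\kappa|I|}\,|I|^n\,|f(x)|,\qquad x\in I.$$
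\end{lem}

\begin{proof}
By lemma \ref{real} we may assume that the zero sequence $Z$ of $f$ is real. Write $\tau=\tau(f)$. By Theorem B there are $a<d$ and $Z'\supset Z$ such that $\psi(x)=n_{Z'}(x)-ax$ belongs to $L^1(\Pi)$. Choose $0<\delta<1/2$ so that
$$d_1=a(1+3\delta)+\delta<d.$$
Put $\Phi=|\psi|+\log(1/|f|)$. Call $J\in\DD$ \emph{good} if $\int_{3J}\Phi\,dx<\delta^2|J|^2$. By lemma \ref{phi}, the intervals that are not good form a short family.

\smallskip
\emph{Step 1: the number of zeros near a good interval.} Let $J=[\alpha,\alpha+\ell)$ be good, and let $J^*=[\alpha-\delta\ell,\alpha+\ell+\delta\ell]$. Let $m$ be the number of zeros of $f$ in $J^*$. If $\alpha-2\delta\ell<x<\alpha-\delta\ell$ and $x'=x+(1+3\delta)\ell$, then $J^*\subset(x,x')$. Hence
$$m\leqslant n_{Z'}(x')-n_{Z'}(x)\leqslant a(1+3\delta)\ell+|\psi(x)|+|\psi(x')|.$$
Averaging over $x$ we obtain $m\leqslant d_1\ell$.

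\smallskip
\emph{Step 2: a polynomial on a good interval.} Let $R$ be the monic polynomial of degree $m$ with these zeros. On the circle $|z-c_J|=3\ell$ we have $|R|\geqslant\ell^m$ and, by \eqref{PL}, $|f|\leqslant e^{3\tau\ell}$. By the maximum principle the function
$$H=3\tau\ell-m\log\ell-\log|f/R|$$
is non-negative inside this circle. It is harmonic in the open rectangle $\{\Re z\in\operatorname{int}J^*,\ |\Im z|<\ell\}$, where $f/R$ has no zeros.

Since $J$ is good, $|f(x_0)|\geqslant e^{-\ell}$ for some $x_0\in J$. Also $|R(x_0)|\leqslant(2\ell)^m$. Hence $H(x_0)\leqslant(3\tau+1+d)\ell$. By Harnack's inequality, $H\leqslant C\ell$ on $J$, where $C$ depends only on $\tau$, $d$ and $\delta$. Thus $|R|\leqslant e^{C\ell}\ell^m|f|$ on $J$. Moving the zeros of $R$ to $\bar J$, we obtain a monic polynomial $P_J$ of degree $m_J\leqslant d_1|J|$, with zeros in $\bar J$, such that
\begin{equation}\label{PJ}
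|P_J(x)|\leqslant e^{C|J|}|J|^{m_J}|f(x)|,\qquad x\in J.
\end{equation}

\smallskip
\emph{Step 3: removing the factor $e^{C|J|}$.} Put $\kappa=(d-d_1)/4$ and fix a power of two $M\geqslant C/\kappa$. Let $I\in\DD$ with $|I|\geqslant M$ be such that its $M$ dyadic parts $J$ of length $|I|/M$ are all good. Put
$$P(x)=(x-c_I)^q\prod_JP_J(x),\qquad q=\lfloor4\kappa|I|\rfloor.$$
The degree $n$ of $P$ is at most $d|I|$. For $x\in J$ we use \eqref{PJ}, the bound $|P_{J'}(x)|\leqslant|I|^{m_{J'}}$ for $J'\neq J$, and $|x-c_I|\leqslant|I|/2$. This gives
$$|P(x)|\leqslant2^{-q}e^{\kappa|I|}|I|^n|f(x)|.$$
Since $4\log2>2$, we have $2^{-q}e^{\kappa|I|}\leqslant e^{-\kappa|I|}$ for large $|I|$.

The excluded intervals $I$ either have bounded length or have a part of length $|I|/M$ that is not good. They form a short family by (S1) and (S3).
\end{proof}

\subsection{From polynomials to an entire function}

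\begin{lem}\label{glue}
Let $\{I_k\}$ be a short partition and $d>0$. Let $P_k$ be monic polynomials of degrees $n_k\leqslant d|I_k|$ with zeros in $\bar I_k$. Then for any $A,\e>0$ there is $f\in\BB$ with $\tau(f)\leqslant\pi d+\e$ such that, for all $k$,
$$|f(x)|\leqslant\frac{e^{-A|I_k|}}{(1+|x|)^A}\cdot\frac{|P_k(x)|}{|I_k|^{n_k}},\qquad x\in I_k.$$
\end{lem}

\begin{proof}
Let $Z$ consist of the zeros of all $P_k$, with multiplicities added. The interval $I_k$ contains at least $\lfloor d|I_k|\rfloor\geqslant n_k$ points of the lattice $d^{-1}\Z$. For each $k$ add points of $I_k$ to the zeros of $P_k$ until their number equals $\#(d^{-1}\Z\cap I_k)$. The resulting sequence $Z'\supset Z$ satisfies
$$|n_{Z'}(x)-dx|\leqslant d|I_k|+O(1)$$
in the interior of $I_k$. Since the partition is short, $n_{Z'}(x)-dx\in L^1(\Pi)$. Hence $D^*(Z)\leqslant d$.

By Theorem B there is $f_1\in\BB$, vanishing on $Z$, with $|f_1|\leqslant1$ on $\R$ and $\tau_1=\tau(f_1)\leqslant\pi d+\e/2$. The function $f_1/P_k$ is entire. On the circle $|z-c_{I_k}|=2|I_k|$ we have $|P_k|\geqslant|I_k|^{n_k}$. By \eqref{PL} and the maximum principle,
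\begin{equation}\label{f1}
|f_1(x)|\leqslant e^{2\tau_1|I_k|}\,\frac{|P_k(x)|}{|I_k|^{n_k}},\qquad x\in I_k.
\end{equation}

Put $\Theta(x)=\sup_k\,(2|I_k|-|x-c_{I_k}|)_+$. Since $|I_k|=o(|c_{I_k}|)$, locally only finitely many terms are non-zero. So $\Theta$ is finite and Lipschitz, and $\Theta\geqslant|I_k|$ on $I_k$. The integral of the $k$-th term against $\Pi$ is $O(s(I_k))$, and hence $\Theta\in L^1(\Pi)$. By Theorem A there is $f_2\in\BB$ with $\tau(f_2)\leqslant\e/2$ and
$$|f_2(x)|\leqslant e^{-(A+2\tau_1)\Theta(x)}(1+|x|)^{-A},\qquad x\in\R.$$
In view of \eqref{f1}, the function $f=f_1f_2$ has the required properties.
\end{proof}

\section{\bf Proofs of main results}\label{proofs}

\subsection{Proof of theorem \ref{main}}
Let $\FF_d$ be the family of all $I\in\DD$ with $N_W(I)>d|I|$.

\smallskip
I) Suppose that $\pi d>\sigma(W)$. Choose $f\in\BB$ with $\tau(f)<\pi d$ and $|f|W\leqslant1$. By lemma \ref{local}, for every $I$ outside a short family there is a monic $P$ of degree $n\leqslant d|I|$ with
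$$\sup_IW|P|\leqslant e^{-\kappa|I|}|I|^n.$$
If $|I|$ is large, then $e^{-\kappa|I|}<1/(d|I|+1)$, and part I of lemma \ref{dual} gives $N_W(I)\leqslant n\leqslant d|I|$. Together with (S1), this shows that $\FF_d$ is short.

\smallskip
II) Suppose that $\FF_d$ is short. By lemma \ref{stop} there is a short partition $\{I_k\}$ with $N_W(I_k)\leqslant d|I_k|$ for all $k$. Part II of lemma \ref{dual} provides monic polynomials $P_k$ of degrees $n_k\leqslant d|I_k|$, with zeros in $\bar I_k$, such that $W|P_k|\leqslant4|I_k|^{n_k}$ on $I_k$. For every $\e>0$, lemma \ref{glue} gives $f\in\BB$ with $\tau(f)\leqslant\pi d+\e$ and $|f|W\leqslant4$ on $\R$. Hence $\sigma(W)\leqslant\pi d$. \qed

\subsection{Proof of theorem \ref{meas}}
Now let $\FF_d$ be the family of all $I\in\DD$ with $N_{\mu,p}(I)>d|I|$.

\smallskip
I) Suppose that $\pi d>\sigma_p(\mu)$. Choose $f\in\BB$ with $\tau(f)<\pi d$, $|f|\leqslant1$ on $\R$ and $\int|f|^pd\mu\leqslant1$. The polynomials given by lemma \ref{local} satisfy \eqref{mup}. So $N_{\mu,p}(I)\leqslant d|I|$ outside a short family, that is, $\FF_d$ is short.

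\smallskip
II) Suppose that $\FF_d$ is short. By lemma \ref{stop} there are a short dyadic partition $\{I_k\}$ and monic polynomials $P_k$ of degrees $n_k\leqslant d|I_k|$ satisfying \eqref{mup} on $I_k$. We may assume that the zeros of $P_k$ lie in $\bar I_k$. Let $f$ be given by lemma \ref{glue} with $A=2/p$. Then $\tau(f)\leqslant\pi d+\e$ and
$$\int|f|^pd\mu\leqslant\sum_k\ \sup_{x\in I_k}\frac1{(1+|x|)^2}<\infty,$$
because the intervals $I_k$ are disjoint and have length at least $1$. Hence $\sigma_p(\mu)\leqslant\pi d$. \qed

\end{document}
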